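\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}

\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\Q{\mathbb{Q}}
\def\A{\mathcal{A}}
\def\F{\mathcal{F}}

\begin{document}

\title{Random walks in Weyl chambers of large rank\\ and the Airy line ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a random walk in $\Z^N$ with independent coordinates, conditioned
to stay in a Weyl chamber and penalized by a factor $e^{-\lambda}$ for each unit
of area under its coordinates. The steps follow an arbitrary symmetric law with
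support $\{-m,\ldots,m\}$, so that no exact formula is available. We prove that
the highest coordinates, seen from the position of the first one, converge to
the Airy line ensemble when $\lambda\to0$ and $N\to\infty$. No relation between
$N$ and $\lambda$ is required. In particular $N$ may be of order $1/\lambda$, in
which case the result describes the border of a facet of a macroscopic random
surface. For log-concave steps the centering can be taken deterministic, and the
first coordinate has Tracy--Widom fluctuations. The proof combines reversibility
with an interlacing inequality, which together reduce the problem to the
characterization theorem of Aggarwal and Huang.
\end{abstract}

\tableofcontents

\section{Introduction}

This article is concerned with random walks conditioned to stay in a Weyl
chamber when the rank tends to infinity. We show that a limit which is known for
walks governed by representation theory persists for general steps, without any
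restriction on the growth of the rank.

The ballot walk is the basic example. O'Connell \cite{OC} obtained its
conditioned law from the Robinson--Schensted correspondence. Lecouvey, Lesigne
and Peign\'e \cite{LLP} extended this to all minuscule representations by means
of crystals and of the Pitman transform of \cite{BBO}: the transition matrix of
the conditioned walk is then a quotient of Weyl characters. In type $A$, formulas
of this kind are determinants and can be analysed in large rank. The first
coordinate has Tracy--Widom fluctuations \cite{Jo}, and for several such walks
the highest coordinates are known to converge to the Airy line ensemble
\cite{DNV}. It is also proved in \cite{LLP} that the Pitman transform ceases to
give the conditioned wal, as soon as the representation is not minuscule. One
would like to know whether the large rank behavior belongs to the algebraic
structure or to the conditioning itself.

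For general steps, the case of a fixed rank is well understood \cite{EK,DW}. In
growing rank, Denisov, FitzGerald and Wachtel \cite{DFW} obtained the Airy line
ensemble for a class of continuous time walks containing those with log-concave
jump density, provided that the number of walks grows more slowly than the power
$3/50$ of the number of steps. The paths are then very far from each other and
the whole system is close to a Brownian one. The difficulty in going further is
that, when the rank is comparable with the number of steps, most paths lie at a
bounded distance from their neighbors and no Brownian approximation of the system
exists.

We work with the stationary version of the problem, introduced by Ioffe, Velenik
and Wachtel \cite{IVW}. Let $p$ be a symmetric probability on $\Z$ with support
$\{-m,\ldots,m\}$ and variance $\sigma^2$. Take $N$ independent walks with step
law $p$, condition them to stay in the chamber
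\[
P_+=\{x\in\Z^N\mid x_1\geq\cdots\geq x_N\geq0\},
\]
and give each trajectory the weight $\exp(-\lambda\sum_{t}\sum_i x_i(t))$. The
possible steps are the weights of the irreducible $\mathfrak{so}_{2N+1}$-module
of highest weight $(m,\ldots,m)$, which is not minuscule. On an infinite time
interval one gets a stationary Markov chain $X=(X_1,\ldots,X_N)$. Its coordinates
are the level lines of a random surface and $X_1$ is the border of a flat facet.
For fixed $N$ and $\lambda\to0$, it is proved in \cite{IVW} that such walks converge
to non-intersecting Ferrari--Spohn diffusions. These diffusions are determinantal.
Ferrari and Shlosman \cite{FSh} showed that the highest one converges to the
Airy$_2$ process when $N\to\infty$, and Dimitrov and Serio \cite{DS} proved the
convergence of the whole ensemble. This settles the iterated limit. A macroscopic
surface, however, has a number of level lines of order $1/\lambda$. In that regime
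Airy fluctuations of the facet border were established for a solvable model by
Ferrari and Spohn \cite{FSp}, and predicted on physical grounds for general short
range models in \cite{FPS}.

Write $\A=(\A_i)_{i\geq1}$ for the Airy line ensemble and set
\[
\tau\sim\Bigl(\frac{2}{\lambda^2\sigma^2}\Bigr)^{1/3},\qquad
h\sim\Bigl(\frac{\sigma^2}{2\lambda}\Bigr)^{1/3}.
\]
Theorem \ref{Th_main} states that, for every $p$ as above,
\[
\Bigl(\frac{X_i(\tau t)-X_1(0)}{h}\Bigr)_{i\geq1,\,t\in\R}\ \longrightarrow\
\bigl(\A_i(t)-\A_1(0)\bigr)_{i\geq1,\,t\in\R}
\]
in law when $\lambda\to0$ and $N\to\infty$ \emph{in any manner}. The law $p$ enters
only through its variance, and no monotonicity is assumed. When $p$ is
log-concave, Theorem \ref{Th_TW} provides real numbers $c=c(N,\lambda)$ such that
\[
\Bigl(\frac{X_i(\tau t)-c}{h}\Bigr)_{i\geq1,\,t\in\R}\ \longrightarrow\ \A .
\]
Both results survive the addition of a finite range repulsion between the paths
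(Theorem \ref{Th_rep}). We know of no earlier proof of convergence to the Airy line
ensemble for walks with a general step law in which the number of paths is
allowed to be macroscopic.

Our main external input is the theorem of Aggarwal and Huang \cite{AH}: an
ensemble with the Brownian Gibbs property of Corwin and Hammond \cite{CH}, whose
first curve is close to a parabola, is the Airy line ensemble up to an affine
shift. In its usual applications, the position of the first curve is located
beforehand by an exact computation. We never locate it. The increments of all the
coordinates are bounded, uniformly in $N$, by the forward and backward martingale
decomposition of Lyons and Zheng \cite{LZ}, in the discrete form of \cite{NPSS}. A
random deformation of the trajectories shows that the highest paths do not stick
together. This yields limits which have the Gibbs property only up to a vertical
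translation. The translation is then controlled by an interlacing inequality
(Proposition \ref{Prop_inter}): the difference between two independent copies of
the first curve is stochastically smaller than the gap between the first two
curves. Comparing a surface with a shifted copy of itself is an idea found in
Sheffield's work \cite{Sh}. For Theorem \ref{Th_main} the inequality is applied to
the Brownian limit only, which is why $p$ need not be log-concave.

Stationarity is essential to this method. We do not treat the walk without area
weight, so that our results do not contain those of \cite{DFW}. We also assume
bounded symmetric steps, and the constant $c$ is defined through a median rather
than by a formula.

Section \ref{Sec_back} collects the facts we need on line ensembles, and Section
\ref{Sec_walk} constructs the chain $X$. The estimates which are uniform in the
rank occupy Section \ref{Sec_est}. Section \ref{Sec_inter} contains the interlacing
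inequality and an extension of the theorem of \cite{AH}. The two convergence
theorems are deduced in Section \ref{Sec_conv}, and interacting paths are considered
in Section \ref{Sec_comp}. One technical proof is deferred to the Appendix.

\section{Background on line ensembles}\label{Sec_back}

\subsection{Brownian bridges with an area weight}\label{subsec_Q}

A \emph{line ensemble} is a random sequence $Z=(Z_i)_{i\geq1}$ of continuous
functions on $\R$. Convergence in law refers to the uniform convergence on compact
subsets of $\{1,2,\ldots\}\times\R$. For a real random variable $S$, we write $Z+S$
for the ensemble $(Z_i+S)_{i\geq1}$. All Brownian bridges have variance $2$ per unit
of time.

Fix integers $k,n\geq1$. A \emph{boundary datum} is a triple $b=(b^-,b^+,f)$, where
$b^\pm\in\R^k$ and the \emph{floor} $f$ is either a continuous function on $[-n,n]$
or the constant $-\infty$. It is \emph{regular} when
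\[
b_1^\pm>\cdots>b_k^\pm>f(\pm n).
\]
A sequence of data converges when the vectors $b^\pm$ converge and the floors
converge uniformly, possibly to $-\infty$. For $b$ regular, take independent
Brownian bridges $B_1,\ldots,B_k$ on $[-n,n]$ with $B_i(\pm n)=b_i^\pm$. We denote by
$\Q_b$ the probability whose density with respect to their law is proportional to
\begin{equation}\label{defQ}
\exp\Bigl(-\sum_{i=1}^k\int_{-n}^nB_i(t)\,dt\Bigr)\,
\mathbf 1\{B_1>\cdots>B_k>f\}.
\end{equation}
Adding a constant to the datum adds the same constant to the curves. By the
Cameron--Martin formula, the exponential factor in (\ref{defQ}) amounts to adding
$t^2-n^2$ to each bridge.

The $n$-th datum of a line ensemble $Z$ is given by $k=n$, $b_i^\pm=Z_i(\pm n)$ and
$f=Z_{n+1}$. Let $\F_n(Z)$ be the $\sigma$-field generated by the $Z_i(t)$ with $i>n$
or $|t|\geq n$. We say that $Z$ is \emph{$n$-Gibbs} when its $n$-th datum $b$ is almost
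surely regular and the conditional law of $(Z_1,\ldots,Z_n)$ on $[-n,n]$, given
$\F_n(Z)$, is $\Q_b$. Such an ensemble is $n'$-Gibbs for $n'\leq n$, by the Markov
property of bridges. Moreover $Z+S$ is again $n$-Gibbs when $S$ is
$\F_n(Z)$-measurable. We say that $Z$ is \emph{Gibbs} when it is $n$-Gibbs for all $n$.
This is equivalent to the Brownian Gibbs property of \cite{CH} for the curves
$Z_i(t)-t^2$.

\subsection{The Airy line ensemble}

The Airy line ensemble $\A$ \cite{PS,CH} is the stationary, ordered line ensemble
whose correlation functions are given by the extended Airy kernel. The variable
$\A_1(0)$ follows the GUE Tracy--Widom law, which has a positive density. By
\cite{So}, the number of indices $i$ with $\A_i(0)>-T$ has mean
$\frac2{3\pi}T^{3/2}+O(1)$ and variance $O(\log T)$. Chebyshev's inequality then gives
\begin{equation}\label{rigid}
\A_k(0)+a_k\ \underset{k\to\infty}{\longrightarrow}\ 0\quad\text{in probability, where }
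a_k=(3\pi k/2)^{2/3}.
\end{equation}

The next statement is the main theorem of \cite{AH}, applied to the curves
$2^{-1/2}(Z_i(t)-t^2)$.

\begin{theorem}[Aggarwal--Huang]\label{Th_AH}
Let $Z$ be a Gibbs line ensemble. Assume that for each $\varepsilon>0$ there exists
$R>0$ such that
\[
\P\bigl(|Z_1(t)|\leq\varepsilon t^2+R\bigr)\geq1-\varepsilon\quad\text{for all }t\in\R.
\]
Then $Z$ has the law of $(\A_i(t)+\xi t+S)_{i,t}$, for some pair $(\xi,S)$ of real random
variables independent of $\A$.
\end{theorem}

\begin{corollary}\label{Cor_AH}
Let $Z$ be a Gibbs line ensemble such that $\E|Z_1(t)-Z_1(0)|^4\leq Ct^2$ for all $t$.
Then $Z$ has the law of $\A+S$, with $S$ independent of $\A$.
\end{corollary}

\begin{proof}
The probability that $|Z_1(t)|>\varepsilon t^2+2R$ is at most
$\P(|Z_1(0)|>R)+Ct^2(\varepsilon t^2+R)^{-4}$. This tends to $0$ uniformly in $t$ when
$R\to\infty$, so Theorem \ref{Th_AH} applies. Both $Z_1(t)/t$ and $\A_1(t)/t$ tend to $0$
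in probability when $t\to\infty$. Hence $\xi=0$.
\end{proof}

\section{The conditioned random walk}\label{Sec_walk}

From now on $m\geq1$ is an integer, and $p$ is a probability on $\Z$ such that
\[
p(y)=p(-y),\qquad p(y)>0\iff|y|\leq m .
\]
We call $p$ \emph{log-concave} when $p(y)^2\geq p(y-1)p(y+1)$ for all $y$. This is assumed
only where it is stated.

\subsection{A Doob transform}\label{subsec_Doob}

Fix $N\geq1$ and $\lambda>0$. For $x,y\in P_+$, set $|x|=x_1+\cdots+x_N$ and
\[
K(x,y)=e^{-\lambda|x|/2}\,\prod_{i=1}^Np(y_i-x_i)\;e^{-\lambda|y|/2}.
\]
This matrix is symmetric and defines a Hilbert--Schmidt operator on $\ell^2(P_+)$. It is
irreducible and has a positive diagonal, since $p(0)$ and $p(\pm1)$ are positive. By the
Perron--Frobenius theorem, $r=\|K\|$ is a simple eigenvalue with a positive unit
eigenvector $\Phi$, and $r^{-T}K^T$ converges to the projection on $\Phi$. The Doob transform
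\[
\Pi(x,y)=\frac{\Phi(y)}{r\,\Phi(x)}K(x,y)
\]
is a stochastic matrix, reversible with respect to the probability $\Phi^2$. We denote by
$X=(X(t))_{t\in\Z}$ the corresponding stationary Markov chain. Thus
\begin{equation}\label{lawX}
\P\bigl(X(t)=x(t)\text{ for }s\leq t\leq s'\bigr)
=r^{s-s'}\,\Phi(x(s))\,\Phi(x(s'))\prod_{t=s}^{s'-1}K(x(t),x(t+1)).
\end{equation}

Consider the walk with step law $p^{\otimes N}$ on the time interval $[-T,T]$. Condition it
to start and end at $0$ and to stay in $P_+$, and weight it by
$\exp(-\lambda\sum_t|x(t)|)$. The convergence of $r^{-T}K^T$ shows that its finite
dimensional laws tend to (\ref{lawX}) when $T\to\infty$.

\bigskip

\noindent\textbf{Remark:} In \cite{LLP} a drift is introduced by multiplying the probability
of a step by an exponential function of this step. Along a path with fixed ends these
factors have a constant product, so they do not modify $X$.

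\subsection{Scaling and resampling}\label{subsec_scal}

We set
\[
\tau=\Bigl\lceil\Bigl(\frac2{\lambda^2\sigma^2}\Bigr)^{1/3}\Bigr\rceil,\qquad
h=\sigma\sqrt{\tau/2},\qquad Y_i(t)=\frac{X_i(\tau t)}h,
\]
where $X_i$ is extended to real times by linear interpolation. With $Y_i=Y_N$ for $i>N$, this
defines a line ensemble $Y$. Observe that $\sigma^2\tau/h^2=2$ and that $\lambda h\tau\to1$
when $\lambda\to0$. In the sequel we fix an arbitrary sequence of pairs $(N,\lambda)$ with
$N\to\infty$ and $\lambda\to0$. Limits and tightness concerning $X$ or $Y$ refer to this
sequence.

Let $b$ be a datum such that $hb^\pm\in\Z^k$ and $f$ is affine between consecutive points of
$\tau^{-1}\Z$. Take $k$ independent walks $x_1,\ldots,x_k$ with step law $p$ on
$[-n\tau,n\tau]$, with end points $hb^\pm$, and weight them by
\begin{equation}\label{defQl}
\exp\Bigl(-\lambda\sum_{i=1}^k\sum_{|t|<n\tau}x_i(t)\Bigr)\,
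\mathbf 1\{x_1(t)\geq\cdots\geq x_k(t)\geq hf(t/\tau)\text{ for all }t\}.
\end{equation}
When the total weight is positive, we write $\Q_b^\lambda$ for the resulting law of the
curves $B_i(t)=x_i(\tau t)/h$. Formula (\ref{lawX}) gives the following \emph{resampling
property}. For $k<N$, conditionally on the $Y_i(t)$ with $i>k$ or $|t|\geq n$, the curves
$Y_1,\ldots,Y_k$ on $[-n,n]$ have law $\Q_b^\lambda$, where $b_i^\pm=Y_i(\pm n)$ and
$f=Y_{k+1}$. The same is true of $Y-Y_1(-n)$, and of $Y-a/h$ for any integer $a$.

The following form of the invariance principle is proved in the Appendix. The number $k$
of curves is fixed in it.

\begin{lemma}\label{Lem_inv}
Let $b$ be a regular datum. If $b'\to b$, then $\Q_{b'}\to\Q_b$ weakly. If $\lambda\to0$ and
$b_\lambda\to b$, then $\Q^\lambda_{b_\lambda}\to\Q_b$ weakly.
\end{lemma}

\begin{corollary}\label{Cor_closed}
Let $Z^j$ be line ensembles converging in law to $Z$, and assume that the $n$-th datum of $Z$
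is almost surely regular. Suppose that each $Z^j$ is $n$-Gibbs, or that each $Z^j$ has the
resampling property for $k=n$, with a parameter $\lambda_j\to0$. Then $Z$ is $n$-Gibbs.
\end{corollary}

\begin{proof}
Let $F$ be a bounded continuous function of the first $n$ curves on $[-n,n]$, and $H$ a bounded
continuous function of the values with $i>n$ or $|t|\geq n$. We have
$\E[F(Z^j)H(Z^j)]=\E[\Q^j(F)H(Z^j)]$, where $\Q^j$ is $\Q_{b_j}$ or $\Q_{b_j}^{\lambda_j}$ and
$b_j$ is the $n$-th datum of $Z^j$. By Skorokhod's theorem we may assume that $Z^j\to Z$ almost
surely. Lemma \ref{Lem_inv} and dominated convergence give $\E[F(Z)H(Z)]=\E[\Q_b(F)H(Z)]$.
\end{proof}

\section{Estimates which are uniform in the rank}\label{Sec_est}

We prove in this section that $Y-Y_1(0)$ is tight. Nothing will be known, or needed, about the
height $Y_1(0)$ itself.

\subsection{Increments}

\begin{lemma}\label{Lem_incr}
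There is a constant $C$, depending only on $p$, such that for all $N$, $\lambda$, $i$ and all real
numbers $s,t$,
\[
\E|Y_i(t)-Y_i(s)|^4\leq C|t-s|^2 .
\]
\end{lemma}

\begin{proof}
We follow \cite{LZ,NPSS}. Set $g(x)=\sum_y\Pi(x,y)(y_i-x_i)$ and, for $t\in\Z$,
\[
\eta_t=X_i(t+1)-X_i(t)-g(X(t)),\qquad \eta'_t=X_i(t-1)-X_i(t)-g(X(t)).
\]
These variables are bounded by $2m$. The $\eta_t$ are martingale differences. By reversibility,
the $\eta'_t$ are martingale differences for the reversed time. Since
$\eta_t-\eta_t'=X_i(t+1)-X_i(t-1)$, we have
\[
X_i(2\ell)-X_i(0)=\sum_{j=1}^{\ell}\eta_{2j-1}-\sum_{j=1}^{\ell}\eta'_{2j-1}.
\]
By the Azuma--Hoeffding inequality, each sum has a fourth moment at most $Cm^4\ell^2$. As $X_i$ is
stationary and $m$-Lipschitz, we get $\E|X_i(t)-X_i(s)|^4\leq C|t-s|^2$ for all real $s,t$. It
remains to recall that $h^2=\sigma^2\tau/2$.
\end{proof}

\subsection{Raising the highest paths}

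We next show that two consecutive paths are unlikely to be close. To do so, we construct a random
transformation which raises the first $k$ paths at a bounded cost.

A \emph{block} is a sequence $y=(y_1,\ldots,y_\tau)\in\{-m,\ldots,m\}^\tau$. We write
$s(y)=\sum_ty_t$ and $w(y)=\prod_tp(y_t)$.

\begin{lemma}\label{Lem_block}
For each $M>0$ there is a constant $C_M$ with the following property. For $\tau$ large enough and
each integer $0\leq j\leq\sqrt\tau$, there exists a Markov kernel $\Gamma_j$ from the blocks with
$|s(y)|\leq M\sqrt\tau$ to all blocks such that
\begin{enumerate}
\item if $\Gamma_j(y,y')>0$, then $y'_t\geq y_t$ for all $t$ and $s(y')=s(y)+j$;
\item $\sum_yw(y)\Gamma_j(y,y')\leq C_M\,w(y')$ for every block $y'$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $a\in\Z$, let $J(a)=\sum_{z>a}zp(z)$. Since $p$ is centered, $J(a)>0$ for $-m\leq a<m$, and
$J(m)=J(-m-1)=0$. For $|a|\leq m$, set
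\[
u(a)=\frac{J(a)}{p(a)},\qquad d(a)=\frac{J(a-1)}{p(a)}=u(a)+a .
\]
Let $U(y)=\sum_tu(y_t)$. A block with $s(y)\leq\tau/2$ has at least $\tau/4$ entries different from
$m$, so that $U(y)\geq c\tau$ for a constant $c>0$. For such a block, let $\Gamma$ be the kernel which
chooses $t$ with probability $u(y_t)/U(y)$ and adds $1$ to $y_t$.

Consider $y'$ with $|s(y')|\leq(M+1)\sqrt\tau$, and write $y'-e_t$ for the block obtained by
subtracting $1$ from its $t$-th entry. We have $w(y'-e_t)u(y'_t-1)=w(y')d(y'_t)$ when $y'_t>-m$, and
$d(-m)=0$. Moreover $U(y'-e_t)\geq U(y')-\max u$. Therefore, for $\tau$ large enough,
\[
\sum_yw(y)\Gamma(y,y')=w(y')\sum_{t:\,y'_t>-m}\frac{d(y_t')}{U(y'-e_t)}
\leq w(y')\,\frac{U(y')+s(y')}{U(y')-\max u}\leq w(y')\Bigl(1+\frac{C'}{\sqrt\tau}\Bigr),
\]
where $C'$ depends only on $M$ and $p$. Take $\Gamma_j=\Gamma^j$. Starting from $|s(y)|\leq M\sqrt\tau$,
all the blocks visited satisfy $|s|\leq(M+1)\sqrt\tau$. Iterating the inequality $j$ times gives
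Assertion 2 with $C_M=e^{C'}$. Assertion 1 is clear.
\end{proof}

As $p$ is symmetric, the kernel $\Gamma_j^-(y,y')=\Gamma_j(-y,-y')$ satisfies the same inequality. It
lowers the entries of a block by a total amount $j$.

\begin{proposition}\label{Prop_sep}
For each $k\geq1$, we have
$\displaystyle\lim_{\varepsilon\to0}\ \limsup\ \P\bigl(Y_k(0)-Y_{k+1}(0)\leq\varepsilon\bigr)=0$.
\end{proposition}

\begin{proof}
Assume $N>k$ and set $\Delta=X_k(0)-X_{k+1}(0)$. For $1\leq i\leq k$, call \emph{left block} of $X_i$
its sequence of steps during $[-(k-i+1)\tau,-(k-i)\tau]$, and \emph{right block} its sequence of
steps during $[(k-i)\tau,(k-i+1)\tau]$. Let $G$ be the event that these $2k$ blocks satisfy
$|s|\leq M\sqrt\tau$. Lemma \ref{Lem_incr} gives $\P(G^c)\leq CkM^{-4}$.

Fix $0\leq j\leq\sqrt\tau$. On $G$, apply independently $\Gamma_j$ to the left blocks and $\Gamma_j^-$
to the right blocks. The path $X_i$ becomes $X_i+D_i$, where
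\[
0\leq D_i\leq j,\qquad D_i(t)=j\ \text{ for }|t|\leq(k-i)\tau,\qquad
D_i(t)=0\ \text{ for }|t|\geq(k-i+1)\tau .
\]
It follows that
\begin{equation}\label{nested}
D_1\geq D_2\geq\cdots\geq D_k\geq0 .
\end{equation}
The new paths are thus ordered, they lie above $X_{k+1}$, and their values at $\pm k\tau$ are unchanged.
The gap $\Delta$ has increased by exactly $j$, and the total area by at most $2k^2\tau^{3/2}$.

Now condition on the $X_i(t)$ with $i>k$ or $|t|\geq k\tau$. By the resampling property, the probability
of an admissible configuration $\omega$ of the first $k$ paths is proportional to
$W(\omega)e^{-\lambda a(\omega)}$. Here $W$ is the product of the probabilities of the steps and $a$ is the
area. Let $\mathcal T$ be the Markov kernel just described. Lemma \ref{Lem_block} gives
$\sum_{\omega\in G}W(\omega)\mathcal T(\omega,\omega')\leq C_M^{2k}W(\omega')$. Hence, for any $x\in\N$,
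\begin{align*}
\sum_{\omega\in G,\ \Delta(\omega)=x}W(\omega)e^{-\lambda a(\omega)}
&\leq e^{2k^2\lambda\tau^{3/2}}\sum_{\Delta(\omega')=x+j}e^{-\lambda a(\omega')}
\sum_{\omega\in G}W(\omega)\mathcal T(\omega,\omega')\\
&\leq e^{2k^2\lambda\tau^{3/2}}C_M^{2k}\sum_{\Delta(\omega')=x+j}W(\omega')e^{-\lambda a(\omega')},
\end{align*}
where all sums run over admissible configurations. Since $\lambda\tau^{3/2}$ is bounded, we obtain
\[
\P(\Delta=x,\,G)\leq C_{k,M}\,\P(\Delta=x+j).
\]
Summing over $j$ yields $\P(\Delta=x,G)\leq C_{k,M}/\sqrt\tau$. Therefore
\[
\P(\Delta\leq\varepsilon h)\leq CkM^{-4}+C_{k,M}\,\frac{\varepsilon h+1}{\sqrt\tau}.
\]
We conclude by taking the upper limit, then $\varepsilon\to0$, and finally $M\to\infty$.
\end{proof}

By stationarity, the proposition also holds with $0$ replaced by any integer time.

\subsection{Tightness}

\begin{proposition}\label{Prop_tight}
The ensembles $Y-Y_1(0)$ are tight. If $Z$ is one of their limit points, then
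$\E|Z_1(t)|^4\leq Ct^2$ for all $t$, and $Z-Z_1(-n)$ is $n$-Gibbs for all $n$.
\end{proposition}

\begin{proof}
By Lemma \ref{Lem_incr} and Kolmogorov's criterion, each process $Y_i-Y_i(0)$ is tight. We have to show
that the gaps $g_k=Y_k(0)-Y_{k+1}(0)$ are tight. Suppose not, and let $k$ be the first index for which
this fails. Along a subsequence, the curves $Y_i-Y_1(0)$ with $i\leq k$, the curve $Y_{k+1}-Y_{k+1}(0)$ and
the variable $g_k\in[0,\infty]$ converge jointly in law, and the limit of $g_k$ is infinite with a
probability $\theta>0$. By Skorokhod's theorem we may assume that the convergence is almost sure.

Fix $n\geq1$ and let $b_\lambda$ be the datum of the first $k$ curves of $Y-Y_1(-n)$ on $[-n,n]$. On an
event of probability $\theta$, it converges to a datum $b$ whose floor is $-\infty$. This datum is almost
surely regular by Proposition \ref{Prop_sep}. For $k$ curves $B_1,\ldots,B_k$, set
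\[
L_n(B)=\sum_{i=1}^k\bigl(B_i(n)+B_i(-n)-2B_i(0)\bigr).
\]
When $f=-\infty$, the indicator in (\ref{defQ}) depends only on the differences of the bridges, and these are
independent of their sum. The exponential factor adds $k(t^2-n^2)$ to this sum. Thus $L_n$ is a
nondegenerate Gaussian variable with mean $2kn^2$ under $\Q_b$. The resampling property, Lemma \ref{Lem_inv}
and Fatou's lemma now give
\[
\liminf\P\bigl(L_n(Y)>2kn^2\bigr)=\liminf\E\bigl[\Q^\lambda_{b_\lambda}(L_n>2kn^2)\bigr]\geq\theta/2 .
\]
On the other hand, Lemma \ref{Lem_incr} bounds this probability by $Cn^{-6}$. This is a contradiction for
large $n$, and tightness follows.

The moment bound passes to the limit by Fatou's lemma. The $n$-th datum of $Z-Z_1(-n)$ is almost surely regular
by Proposition \ref{Prop_sep}. Corollary \ref{Cor_closed}, applied to $Y-Y_1(-n)$, gives the last assertion.
\end{proof}

\section{An interlacing inequality}\label{Sec_inter}

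Theorem \ref{Th_AH} does not apply to the limit points $Z$ of Proposition \ref{Prop_tight}. Indeed $Z_1(0)=0$,
so that $Z$ is not Gibbs, and the translation which makes it $n$-Gibbs depends on $n$. We need to know that the
boundary of a large box determines the height of the first curve up to a bounded error.

\subsection{Comparison with an independent copy}

Let $V=(V_1,\ldots,V_k)$ be a random vector, with $k\geq2$. We say that $V$ has property (I) when
\begin{equation}\tag{I}
\E[\psi(V_1)\varphi(V_{i+1})]\leq\E[\psi(V_1)]\;\E[\varphi(V_i)]
\end{equation}
for all $i<k$ and all bounded continuous functions $\psi,\varphi$ with $\psi\geq0$ and $\varphi$ nondecreasing.
Equivalently, the conditional law of $V_{i+1}$ given $V_1$ is almost surely stochastically smaller than the law
of $V_i$. This property is preserved by convergence in law, and by applying the same increasing affine map to all
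the coordinates.

\begin{lemma}\label{Lem_med}
If $V$ has property (I) and $c$ is a median of $V_1$, then for all $R>0$,
\[
\P(|V_1-c|>R)\leq4\,\P(V_1-V_2>R).
\]
\end{lemma}

\begin{proof}
Let $V_1'$ be an independent copy of $V_1$. Conditioning on $V_1$ and using (I) with $i=1$, we get
\[
\P(V_1'<V_1-R)\leq\P(V_2<V_1-R).
\]
The left-hand side is at least $\frac12\P(V_1>c+R)$, and also at least $\frac12\P(V_1'<c-R)$.
\end{proof}

\begin{proposition}\label{Prop_inter}
The following vectors have property (I):
\begin{enumerate}
\item $(B_1(0),\ldots,B_k(0))$ under $\Q_b^\lambda$, when $p$ is log-concave;
\item $X(0)$, when $p$ is log-concave;
\item $(B_1(0),\ldots,B_k(0))$ under $\Q_b$, for any regular datum $b$ with a continuous floor.
\end{enumerate}
\end{proposition}

\begin{proof}
1: We first recall the usual monotonicity of ordered paths (compare \cite{CH}). Consider two systems with the same
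number of ordered walks, each weighted as in (\ref{defQl}) and possibly constrained to stay below a ceiling. Assume
that the end points, the floor and the ceiling of the first system are lower than or equal to those of the second.
Write $W_1$ and $W_2$ for the two weights, including the probabilities of the steps. For integers
$\alpha,\beta,\alpha',\beta'$, the two numbers $\alpha\wedge\alpha'-\beta\wedge\beta'$ and
$\alpha\vee\alpha'-\beta\vee\beta'$ lie between $\alpha-\beta$ and $\alpha'-\beta'$, and have the same sum as these.
Log-concavity thus gives
\[
p(\alpha\wedge\alpha'-\beta\wedge\beta')\,p(\alpha\vee\alpha'-\beta\vee\beta')\geq p(\alpha-\beta)\,p(\alpha'-\beta').
\]
If $x$ and $x'$ are admissible for the first and the second system respectively, then so are $x\wedge x'$ and
$x\vee x'$, and the sum of the two areas is unchanged. Hence
\begin{equation}\label{Holley}
W_1(x\wedge x')\,W_2(x\vee x')\geq W_1(x)\,W_2(x').
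\end{equation}
By Holley's inequality \cite{Ho} (for weights which may vanish, it follows from the four functions theorem \cite{AD}),
the first system is stochastically lower than the second.

Now let $B$ and $B'$ be independent with law $\Q_b^\lambda$. Given $B_1$, the curves $B_2,\ldots,B_k$ form a system with
end points $b^\pm_2,\ldots,b^\pm_k$, floor $f$ and ceiling $B_1$. Given $B'_k$, the curves $B'_1,\ldots,B'_{k-1}$ form a
system with end points $b_1^\pm,\ldots,b^\pm_{k-1}$, floor $B'_k\geq f$ and no ceiling. The first system is therefore
stochastically lower than the second, whatever the values of $B_1$ and $B_k'$. Averaging over $B'_k$, we obtain
\[
\E[\varphi(B_{i+1}(0))\mid B_1]\leq\E[\varphi(B_i'(0))]
\]
for $i<k$ and $\varphi$ nondecreasing. This implies (I).

2: Apply Assertion 1 with $k=N$, $b^\pm=0$ and $f=0$, and let $n\to\infty$. By \S\ \ref{subsec_Doob}, the vector $hB(0)$
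converges in law to $X(0)$.

3: Apply Assertion 1 to the uniform law on $\{-1,0,1\}$ and to lattice data $b_\lambda\to b$. Then use Lemma
\ref{Lem_inv}.
\end{proof}

Observe that the law $p$ plays no role in Assertion 3.

\subsection{Ensembles which are Gibbs up to translation}

\begin{theorem}\label{Th_char}
Let $Z$ be a line ensemble such that $Z_1(0)=0$ and $\E|Z_1(t)|^4\leq Ct^2$ for all $t$. Assume that $Z-Z_1(-n)$ is
$n$-Gibbs for every $n$. Then $Z$ has the law of $\A-\A_1(0)$.
\end{theorem}

\begin{proof}
For $n\geq2$, set $Z^n=Z-Z_1(-n)$. Let $c_n$ be the smallest median of the conditional law of $Z_1^n(0)$ given
$\F_n(Z^n)$, and put $S_n=Z^n_1(0)-c_n$. Since $c_n$ is $\F_n(Z^n)$-measurable, the ensemble
\[
Z+S_n=Z^n-c_n
\]
is $n$-Gibbs. We apply Lemma \ref{Lem_med} and Assertion 3 of Proposition \ref{Prop_inter} conditionally on
$\F_n(Z^n)$, and then take expectations. This gives
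\[
\P(|S_n|>R)\leq4\,\P\bigl(Z_1(0)-Z_2(0)>R\bigr).
\]
The right-hand side does not depend on $n$, so the sequence $(S_n)$ is tight. Along a subsequence, $(Z,S_n)$ converges
in law to a pair $(\widetilde Z,S)$, where $\widetilde Z$ has the law of $Z$.

Fix $n_0\geq1$. The ensembles $Z+S_n$ are $n_0$-Gibbs for $n\geq n_0$. The $n_0$-th datum of $\widetilde Z+S$ is almost
surely regular, because regularity is invariant under translation. By Corollary \ref{Cor_closed}, $\widetilde Z+S$ is
$n_0$-Gibbs. It is thus a Gibbs ensemble, and Corollary \ref{Cor_AH} shows that it has the law of $\A+S'$ for some
variable $S'$. Subtracting the value of the first curve at time $0$ gives the result.
\end{proof}

\section{Convergence to the Airy line ensemble}\label{Sec_conv}

\subsection{Arbitrary steps}

\begin{theorem}\label{Th_main}
Let $p$ be a symmetric probability with support $\{-m,\ldots,m\}$. When $\lambda\to0$ and $N\to\infty$, with no relation
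between them, the line ensemble
\[
\Bigl(\frac{X_i(\tau t)-X_1(0)}h\Bigr)_{i\geq1,\ t\in\R}
\]
converges in law to $\A-\A_1(0)$.
\end{theorem}

\begin{proof}
By Proposition \ref{Prop_tight}, these ensembles are tight and each limit point satisfies the hypotheses of Theorem
\ref{Th_char}.
\end{proof}

In particular, the increments of $X_1$ converge to those of the Airy$_2$ process, and the gaps between the highest paths
converge to those of the Airy point process. The Tracy--Widom law appears when the first path is measured from a deep one.

\begin{corollary}
Under the same hypotheses, the variable
\[
\frac{X_1(0)-X_k(0)}h-\Bigl(\frac{3\pi k}2\Bigr)^{2/3}
\]
converges in law to the GUE Tracy--Widom distribution when we let first $\lambda\to0$ and $N\to\infty$, and then
$k\to\infty$.
\end{corollary}

\begin{proof}
The first limit is $\A_1(0)-(\A_k(0)+a_k)$. It suffices to apply (\ref{rigid}).
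\end{proof}

\subsection{Log-concave steps}

Let $\mu=\mu(N,\lambda)\in\N$ be a median of $X_1(0)$, and let $\mu_{\mathrm{TW}}$ be the median of the GUE Tracy--Widom law.

\begin{theorem}\label{Th_TW}
Assume moreover that $p$ is log-concave, and set $c=\mu-h\mu_{\mathrm{TW}}$. When $\lambda\to0$ and $N\to\infty$, with no
relation between them, the line ensemble
\[
\Bigl(\frac{X_i(\tau t)-c}h\Bigr)_{i\geq1,\ t\in\R}
\]
converges in law to $\A$. In particular $(X_1(0)-c)/h$ converges to the GUE Tracy--Widom law.
\end{theorem}

\begin{proof}
By Assertion 2 of Proposition \ref{Prop_inter} and Lemma \ref{Lem_med},
\[
\P(|Y_1(0)-\mu/h|>R)\leq4\,\P(Y_1(0)-Y_2(0)>R).
\]
Together with Proposition \ref{Prop_tight}, this shows that $Y-\mu/h$ is tight. Let $Z$ be a limit point. It is Gibbs by
Proposition \ref{Prop_sep} and Corollary \ref{Cor_closed}. By Lemma \ref{Lem_incr} and Corollary \ref{Cor_AH}, we may write
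$Z=\A+S$ with $S$ independent of $\A$. We are going to prove that $S$ is constant.

Property (I) passes from $X(0)$ to the vectors $(Z_1(0),\ldots,Z_{k+1}(0))$. Take $\varphi(x)=(1+e^{-x})^{-1}$. We get, for
all $k\geq1$,
\[
\E\bigl[\varphi(S+\A_1(0))\,\varphi(S+\A_{k+1}(0)+a_k)\bigr]
\leq\E\bigl[\varphi(S+\A_1(0))\bigr]\;\E\bigl[\varphi(S+\A_k(0)+a_k)\bigr].
\]
Since $a_{k+1}-a_k\to0$, it follows from (\ref{rigid}) that both $\A_k(0)+a_k$ and $\A_{k+1}(0)+a_k$ tend to $0$ in
probability. Set $\Psi(x)=\E[\varphi(x+\A_1(0))]$. Letting $k\to\infty$ and using the independence of $S$ and $\A$, we obtain
\[
\E[\Psi(S)\varphi(S)]\leq\E[\Psi(S)]\;\E[\varphi(S)].
\]
If $S'$ is an independent copy of $S$, this reads
\[
\E\bigl[(\Psi(S)-\Psi(S'))(\varphi(S)-\varphi(S'))\bigr]\leq0.
\]
Both $\Psi$ and $\varphi$ are strictly increasing. Hence $S=S'$ almost surely, that is, $S$ is constant.

Finally $0$ is a median of $Y_1(0)-\mu/h$, and therefore of its limit $\A_1(0)+S$. The Tracy--Widom law has a unique median,
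so $S=-\mu_{\mathrm{TW}}$. Thus $Y-\mu/h$ converges to $\A-\mu_{\mathrm{TW}}$, as claimed.
\end{proof}

\noindent\textbf{Remark:} The scales $\tau$ and $h$ do not depend on $N$. The dense part of the system, where the paths are
at bounded distances from each other and the whole law $p$ matters, affects the limit only through the number $c$.

\section{Complementary results}\label{Sec_comp}

\subsection{Paths with a repulsive interaction}

Let $v:\N\to(0,1]$ be a nondecreasing function, equal to $1$ outside a finite set. For $x\in P_+$, put
$v(x)=\prod_{i<N}v(x_i-x_{i+1})$. The matrix $v(x)^{1/2}K(x,y)v(y)^{1/2}$ has all the properties of $K$ listed in
\S\ \ref{subsec_Doob}. It defines a stationary reversible chain $X^v$, in which neighboring paths repel each other at short
distance.

\begin{theorem}\label{Th_rep}
Theorem \ref{Th_main} holds for $X^v$, with the same scales $\tau$ and $h$. If $p$ and $v$ are log-concave, Theorem
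\ref{Th_TW} holds for $X^v$ as well.
\end{theorem}

\begin{proof}
In the resampling property, the weight (\ref{defQl}) is multiplied by
\[
\prod_{|t|<n\tau}\ \prod_{i=1}^kv(x_i(t)-x_{i+1}(t)),
\]
where $x_{k+1}$ is the floor. This factor intervenes at three places.

In Lemma \ref{Lem_inv}, it is bounded by $1$. It equals $1$ for small $\lambda$ whenever the limiting bridges are strictly
ordered and strictly above the floor. The proof given in the Appendix is thus unchanged.

In Proposition \ref{Prop_sep}, the inequalities (\ref{nested}) show that the transformation decreases no gap. Hence it does
not decrease the new factor, and the estimate of $\P(\Delta=x,G)$ remains valid.

The last place is Assertion 2 of Proposition \ref{Prop_inter}, which is needed only for Theorem \ref{Th_TW}. We must check
(\ref{Holley}) for the two conditioned systems of $N-1$ paths. The interactions inside each system are treated like the
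factors $p$, using the log-concavity of $v$. The first system has in addition an interaction with its ceiling, which is a
nonincreasing function of the configuration. The second has an interaction with its floor, which is nondecreasing. Both are
compatible with (\ref{Holley}).

Lemma \ref{Lem_incr} uses only reversibility and the bound on the steps. The rest of the argument relies on these
statements alone.
\end{proof}

\section{Appendix: Proof of the invariance principle}

We prove Lemma \ref{Lem_inv}, beginning with its second assertion. Let $B^\lambda$ be a family of $k$ independent rescaled
walks with end points $b_\lambda^\pm$, before any weight is applied. Let $B$ be a family of $k$ independent Brownian bridges
with end points $b^\pm$.

The law $p$ is aperiodic. By the local limit theorem, the finite dimensional laws of $B^\lambda$ converge to those of $B$. The
same theorem shows that the first half of $B^\lambda$ has a density, bounded uniformly in small $\lambda$, with respect to the
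law of free walks started at $b_\lambda^-$. The second half has the same property with respect to free walks run backward from
$b^+_\lambda$. Donsker's theorem then gives tightness, so that $B^\lambda\to B$ in law. The maximal Azuma--Hoeffding inequality
shows that $\E\exp(C\|B^\lambda\|_\infty)$ remains bounded for each $C>0$. By Skorokhod's theorem we may assume that
$B^\lambda\to B$ uniformly, almost surely. Since $\lambda h\tau\to1$, the exponential factor of (\ref{defQl}) converges almost
surely and in $L^1$ to that of (\ref{defQ}).

It remains to deal with the indicators. Set $B_{k+1}=f$ and
\[
\delta(B)=\min_{i\leq k}\ \min_{|t|\leq n}\bigl(B_i(t)-B_{i+1}(t)\bigr).
\]
As $b$ is regular, there are continuous curves with end points $b^\pm$ for which $\delta>0$. Brownian bridges have full support,
so $\P(\delta(B)>0)>0$.

We claim that $\P(\delta(B)=0)=0$. The function $e$ with coordinates $e_i(t)=(k+1-i)(n^2-t^2)$ belongs to the Cameron--Martin
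space. We can thus write $B=B^\perp+\zeta e$, where $\zeta$ is a nondegenerate Gaussian variable independent of $B^\perp$.
Suppose that $\delta(B^\perp+ze)=0$ and let $z'>z$. The differences of consecutive curves of $B^\perp+z'e$ are positive on
$(-n,n)$, and they are positive at $\pm n$ by regularity. So $\delta(B^\perp+z'e)>0$. Given $B^\perp$, at most one value of
$\zeta$ gives $\delta(B)=0$, which proves the claim.

The indicator of (\ref{defQl}) therefore converges almost surely to that of (\ref{defQ}). The full weights converge in $L^1$ to a
limit with positive expectation, and this gives $\Q^\lambda_{b_\lambda}\to\Q_b$.

For the first assertion, replace $B^\lambda$ by the bridges obtained from $B$ by adding the affine functions which move its end
points to those of $b'$. The same argument applies.\ \rule{0.5em}{0.5em}

\begin{thebibliography}{99}

\bibitem{AH} A. Aggarwal and J. Huang, Strong characterization for the Airy line ensemble, arXiv:2308.11908.

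\bibitem{AD} R. Ahlswede and D. E. Daykin, An inequality for the weights of two families of sets, their unions and
intersections, Z. Wahrsch. Verw. Gebiete 43 (1978).

\bibitem{BBO} P. Biane, P. Bougerol and N. O'Connell, Littelmann paths and Brownian paths, Duke Math. J. 130 (2005).

\bibitem{CH} I. Corwin and A. Hammond, Brownian Gibbs property for Airy line ensembles, Invent. Math. 195 (2014).

\bibitem{DNV} D. Dauvergne, M. Nica and B. Vir\'ag, Uniform convergence to the Airy line ensemble, Ann. Inst. H. Poincar\'e
Probab. Stat. 59 (2023).

\bibitem{DFW} D. Denisov, W. FitzGerald and V. Wachtel, Ordered random walks and the Airy line ensemble, arXiv preprint (2024).

\bibitem{DW} D. Denisov and V. Wachtel, Conditional limit theorems for ordered random walks, Electron. J. Probab. 15 (2010).

\bibitem{DS} E. Dimitrov and C. Serio, Uniform convergence of Dyson Ferrari--Spohn diffusions to the Airy line ensemble, Ann.
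Inst. H. Poincar\'e Probab. Stat. 61 (2025).

\bibitem{EK} P. Eichelsbacher and W. K\"onig, Ordered random walks, Electron. J. Probab. 13 (2008).

\bibitem{FPS} P. L. Ferrari, M. Pr\"ahofer and H. Spohn, Fluctuations of an atomic ledge bordering a crystalline facet, Phys.
Rev. E 69 (2004).

\bibitem{FSh} P. L. Ferrari and S. Shlosman, The Airy$_2$ process and the 3D Ising model, J. Phys. A 56 (2023).

\bibitem{FSp} P. L. Ferrari and H. Spohn, Step fluctuations for a faceted crystal, J. Stat. Phys. 113 (2003).

\bibitem{Ho} R. Holley, Remarks on the FKG inequalities, Comm. Math. Phys. 36 (1974).

\bibitem{IVW} D. Ioffe, Y. Velenik and V. Wachtel, Dyson Ferrari--Spohn diffusions and ordered walks under area tilts, Probab.
Theory Related Fields 170 (2018).

\bibitem{Jo} K. Johansson, Discrete orthogonal polynomial ensembles and the Plancherel measure, Ann. of Math. 153 (2001).

\bibitem{LLP} C. Lecouvey, E. Lesigne and M. Peign\'e, Random walks in Weyl chambers and crystals, Proc. London Math. Soc. 104
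(2012).

\bibitem{LZ} T. J. Lyons and W. Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result,
Ast\'erisque 157--158 (1988).

\bibitem{NPSS} A. Naor, Y. Peres, O. Schramm and S. Sheffield, Markov chains in smooth Banach spaces and Gromov-hyperbolic metric
spaces, Duke Math. J. 134 (2006).

\bibitem{OC} N. O'Connell, A path-transformation for random walks and the Robinson--Schensted correspondence, Trans. Amer. Math.
Soc. 355 (2003).

\bibitem{PS} M. Pr\"ahofer and H. Spohn, Scale invariance of the PNG droplet and the Airy process, J. Stat. Phys. 108 (2002).

\bibitem{Sh} S. Sheffield, Random surfaces, Ast\'erisque 304 (2005).

\bibitem{So} A. Soshnikov, Gaussian fluctuation for the number of particles in Airy, Bessel, sine, and other determinantal random
point fields, J. Stat. Phys. 100 (2000).

\end{thebibliography}

\end{document}
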